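\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{{\em Proof:}}{\hfill\rule{2mm}{2mm}\medskip}

\def\mM{{\mathbb M}}
\def\mR{{\mathbb R}}
\def\mF{{\mathbb F}}
\def\E{{\mathbb E}}
\def\cF{{\cal F}}
\def\cI{{\cal I}}
\def\cR{{\cal R}}
\def\cV{{\cal V}}
\def\bc{{\bf c}}
\def\bv{{\bf v}}
\def\one{{\bf 1}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Tight Inapproximability for Geometric Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $m$ points and $n$ objects of some simple shape, the
{\em geometric set cover} problem asks for the fewest objects that
cover the points. The greedy algorithm comes within a logarithmic
factor of the optimum. Clarkson and Varadarajan obtained better
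factors for several shapes, and asked whether a sub-logarithmic
factor is possible for unit balls in $\mR^3$. We show that it is not,
unless NP has randomized quasi-polynomial time algorithms. The same
$\Omega(\log(m+n))$ lower bound holds for axis-parallel rectangles in
$\mR^2$, and for halfspaces and unit cubes in $\mR^4$. The proof uses
a multi-prover system that eliminates assignments in stages of
geometrically decreasing cost, and transfers it to geometry by means
of hypergraph containers. We also show, unconditionally, that
$\epsilon$-nets for balls in $\mR^3$, even unit balls, can require
$\Omega(\frac1\epsilon\log\frac1\epsilon)$ points. This is tight, and
answers a question of Mustafa and Varadarajan.
\end{abstract}

\section{Introduction}

An instance of {\em set cover} consists of a set $\mM$ of $m$ points
and a collection $S$ of $n$ sets. A {\em cover} is a subcollection
whose union contains $\mM$, and we write $c$ for the size of a
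smallest cover. The greedy algorithm finds a cover of size
$O(c\log m)$. For arbitrary sets this is best possible. Lund and
Yannakakis \cite{LY} and Feige \cite{F} showed this assuming that NP
has no quasi-polynomial time algorithms, and it is now known under
$\mathrm{P}\ne\mathrm{NP}$ \cite{DS}.

When the sets are simple geometric objects one may hope for more, and
the main tool has been the $\epsilon$-net. A {\em $1/r$-net} for $S$
is a subcollection covering every point that lies in at least $n/r$
members of $S$. Objects of bounded complexity have $1/r$-nets of size
$O(r\log r)$ \cite{HW}, which leads to an $O(\log c)$ approximation
\cite{Cla,BG}. Clarkson and Varadarajan \cite{CV} showed that low
union complexity gives smaller nets, and so better approximations.
Among their results is a constant factor for axis-parallel unit cubes
in $\mR^3$. Their method has since been sharpened and extended to
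weighted problems \cite{AES,V,CGKS}, and local search gives an
approximation scheme for halfspaces in $\mR^3$ \cite{MR}. Their paper
ends with the question of whether a sub-logarithmic factor can be
achieved in polynomial time for unit balls in $\mR^3$.

There are limits to what nets can do. Pach and Tardos \cite{PT} showed
that the $O(r\log r)$ bound is tight for axis-parallel rectangles in
$\mR^2$ and for halfspaces in $\mR^4$. For balls in $\mR^3$, Mustafa
and Varadarajan \cite{MV} asked whether it is tight in the
{\em primal} setting, where a subset of a point set must meet every
ball containing a $1/r$ fraction of the points. Cao, Xiao and Zhao
\cite{CXZ} recently proved a primal lower bound of
$\Omega(r\log\log r)$, and an $\Omega(r\log r)$ bound for nets in the
covering sense above. Both bounds use balls of varying radii.

A lower bound for nets does not rule out algorithms of other kinds.
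Chan and Grant \cite{CG} proved APX-hardness for several geometric
covering problems, including rectangles in $\mR^2$ and halfspaces in
$\mR^4$. Elbassioni, Gajjala and Ray \cite{EGR} recently excluded
every constant factor for hitting boxes in $\mR^3$, or halfspaces in
$\mR^6$, with points from a given set. These results leave room for
factors such as $\log\log c$.

\paragraph{Our Results.}
We answer the question of Clarkson and Varadarajan in the negative.
Theorem~\ref{thm balls} gives a constant $c_0>0$ such that covering by
unit balls in $\mR^3$ has no polynomial time
$c_0\log(m+n)$-approximation, unless 3SAT on inputs of size $N$ can be
solved in randomized time $2^{O(\log^3N)}$. So the greedy algorithm
and the $O(\log c)$ algorithms are optimal up to a constant factor.
Theorem~\ref{thm others} gives the same bound for rectangles in
$\mR^2$, and for halfspaces and unit cubes in $\mR^4$.
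Theorem~\ref{thm nets} shows that unit balls in $\mR^3$ can require
$1/r$-nets of size $\Omega(r\log r)$, in both the covering and the
primal settings. This answers the question of Mustafa and Varadarajan.

The hardness results all come from one reduction,
Theorem~\ref{thm blocks}, to covering by rectangles of the kind used
by Pach and Tardos. As in \cite{LY}, objects stand for answers of
provers, a small cover yields a short list of answers for each
question, and a point to be covered stands for a collection of answers
that no consistent assignment avoids. The difficulty is one of size.
For a gap of $k$ we must defeat lists of length $\Omega(k)$, and for
$k$ to be logarithmic in the size of the instance, a point must be
described by $O(k)$ bits. So we can spend only $O(1)$ bits per answer,
on average.

We therefore eliminate assignments in stages. Stage $0$ hashes them
into $k$ classes and eliminates most of the classes. Each later stage
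refines the surviving classes and tests one more constraint. The
number of survivors falls geometrically, while the cost of naming one
grows only linearly, so the total cost is $O(k)$. We credit the
standard techniques involved where they are used.

\section{General results}

A {\em string grid} of side $W$ is a set $X\times Y$ with $|X|=|Y|=W$,
where each of $X$ and $Y$ is a product of finite alphabets of size at
least two. A {\em block} is the set of points $(x,y)$ for which $x$
has a given nonempty prefix and $y$ has a given suffix. In this
section we show that covering by blocks is hard.

Throughout, $\log$ has base two, $[d]:=\{1,\dots,d\}$, and random
choices are uniform and independent unless we say otherwise.

\subsection{Refutations from short lists}\label{sec game}

We start from the following form of the PCP and parallel repetition
theorems.

\begin{lemma}\label{lem pcp}
There is a constant $a$ for which the following holds, with
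$\Sigma:=\mF_2^a$. From a 3SAT formula $\phi$ one can compute in
polynomial time a set $V$ and a list of {\em edges} $(u,v,\Pi)$, with
$u,v\in V$ and $\emptyset\ne\Pi\subseteq\Sigma^2$, such that the two
endpoints of a random edge have the same distribution $\nu$, and:
\begin{enumerate}
\item If $\phi$ is satisfiable, some $\psi:V\to\Sigma$ has
$(\psi(u),\psi(v))\in\Pi$ for every edge.
\item Otherwise, let $r\ge1$ and draw $r$ random edges
$(u_i,v_i,\Pi_i)$. If $\alpha\in\Sigma^r$ is a function of
$(u_1,\dots,u_r)$ and $\beta\in\Sigma^r$ is a function of
$(v_1,\dots,v_r)$, then the probability that
$(\alpha_i,\beta_i)\in\Pi_i$ for all $i$ is at most $2^{-11r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The PCP theorem \cite{AS,ALMSS} gives a clause-versus-variable game
whose value is either $1$ or bounded away from $1$. Listing each edge
in both directions preserves this. By Raz's theorem \cite{Raz}, in the
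second case the $\ell$-fold repetition of this symmetric game has
value $2^{-\Omega(\ell)}$. Take its $\ell_0$-fold repetition, for a
large constant $\ell_0$.
\end{proof}

Say that $(\alpha,\beta)$ is {\em valid} if
$(\alpha_i,\beta_i)\in\Pi_i$ for all $i$. Let $t=2^R$ be large, let
$k:=t^3$, and for $0\le r\le R$ put
\[
K_r:=8^rk,\qquad H_r:=2^{(2a+10)r}K_r,\qquad B_r:=k/2^r,\qquad
\mu_r:=16^r.
\]
There are $2R+1$ {\em provers}: one of stage $0$, and a left and a
right prover of each stage $r\ge1$. The {\em answers} of a stage $r$
prover are the vectors in $\mF_2^{\log K_r}$. Their first $\log B_r$
coordinates divide them into $B_r$ {\em slots} of $\mu_r$ answers
each. A {\em question} for this prover is a pair $(\bv,\lambda)$,
where $\bv\in V^{t+r}$ and $\lambda$ is a linear map from
$\Sigma^{t+r}$ to the answers.

The {\em verifier} chooses questions as follows. It draws
$\bc\in V^t$ from $\nu^t$, draws $R$ random edges $(u_i,v_i,\Pi_i)$,
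and draws a random linear map $h:\Sigma^t\to\mF_2^{\log H_R}$. Let
$h_r$ consist of the first $\log H_r$ coordinates of $h$. The stage
$0$ question is $(\bc,h_0)$. For the left prover of stage $r$, the
verifier draws a permutation $\pi$ of $t+r$ positions, a surjective
linear map $A:\mF_2^{\log H_r}\to\mF_2^{\log K_r}$, and a linear map
$A':\Sigma^r\to\mF_2^{\log K_r}$. The question is given by
\[
\bv:=\pi(\bc,u_1,\dots,u_r),\qquad
\lambda(\pi(z,\alpha)):=Ah_rz+A'\alpha
\quad(z\in\Sigma^t,\ \alpha\in\Sigma^r).
\]
The right prover is treated in the same way, with $v_1,\dots,v_r$ and
with fresh $\pi,A,A'$. (Hiding the tested positions among many common
ones is in the spirit of Feige and Kilian \cite{FK}.)

A {\em candidate} is a triple
$(z,\alpha,\beta)\in\Sigma^t\times\Sigma^R\times\Sigma^R$ with
$(\alpha,\beta)$ valid. It gives an answer to each prover: $h_0z$ at
stage $0$, and $Ah_rz+A'(\alpha_1,\dots,\alpha_r)$ to the left prover
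of stage $r$, and likewise with $\beta$ on the right. A
{\em refutation} is a choice of a set $U_P$ of answers for each prover
$P$, such that every candidate gives some $P$ an answer in $U_P$.

We will show that refutations are easy to find if $\phi$ is
unsatisfiable. The first lemma says that if two provers often list the
same hash value, then they are correlated with the same $z$. Sorting
Fourier coefficients by rank, as we do, is familiar from the study of
the Grassmann and shortcode graphs \cite{KMS,BKS}.

\begin{lemma}\label{lem mix}
Let $L\le K\le H$, where $K=2^j\ge2$ and $H=2^J$. Let
$f:\mF_2^{j\times\ell}\times\mF_2^j\to[0,1]$ satisfy
$\sum_\zeta f(\lambda,\zeta)=L$ for every $\lambda$. For
$z\in\mF_2^\ell$, $h\in\mF_2^{J\times\ell}$ and $\xi\in\mF_2^J$, put
\[
g(z):=\E_\lambda f(\lambda,\lambda z)-L/K,\qquad
F(h,\xi):=\E_Af(Ah,A\xi),
\]
where $A$ is a random $j\times J$ matrix of rank $j$. Then
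$\sum_zg(z)^2\le L$. If $f',g',F'$ are another such triple, and
$4L/K\le\gamma\le1$, then for random $h$ the expected number of $\xi$
with $F(h,\xi)>\gamma$ and $F'(h,\xi)>\gamma$ is
\[
O(\gamma^{-4})\Big(\sum_zg(z)^2g'(z)^2+LK/H\Big).
\]
\end{lemma}

\begin{proof}
Regard $(\lambda,\zeta)$ and $(h,\xi)$ as matrices with $\ell+1$
columns, and write $f=\sum_M\hat f(M)(-1)^{\langle M,\cdot\rangle}$.
We have $\sum_M\hat f(M)^2=\E f^2\le L/K$. For fixed $M$, the matrix
$A^TM$ is uniform among the $J$-row matrices with the same row space
as $M$. Hence $F=\sum_Eg_E\Phi_E$. Here $E$ ranges over the possible
row spaces, $g_E$ is the sum of $\hat f(M)$ over the $M$ with row
space $E$, and $\Phi_E$ is the average of the characters of the
$J$-row matrices with row space $E$. The $\Phi_E$ are orthogonal. If
$\dim E=d$, the two kinds of matrices number $\prod_{i<d}(K-2^i)$ and
$\prod_{i<d}(H-2^i)$, so Cauchy--Schwarz gives
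\[
\E(g_E\Phi_E)^2\le(K/H)^d\sum_{M\text{ with row space }E}\hat f(M)^2.
\]

Consider $d=1$. If $E$ is spanned by $(z,0)$ then $g_E=0$, because
$\sum_\zeta f(\lambda,\zeta)$ is constant. If $E$ is spanned by
$(z,1)$ then $g_E=\E[f\cdot(K\one[\lambda z=\zeta]-1)]=g(z)$, and
$\Phi_E=\frac H{H-1}\chi_z$, where $\chi_z:=\one[hz=\xi]-1/H$. Each
$g(z)$ is a sum of $K-1$ coefficients, so $\sum_zg(z)^2\le L$.
Moreover
\[
F=\frac LK+\frac H{H-1}G+F_2,\qquad G:=\sum_zg(z)\chi_z,\qquad
\E F_2^2\le\frac{LK}{H^2}.
\]
Thus $F>\gamma$ implies $|G|\ge\gamma/4$ or $|F_2|\ge\gamma/4$. The
latter holds for an expected $O(\gamma^{-2}LK/H)$ values of $\xi$, and
the same is true of $F'$. By Markov's inequality, it remains to show
that
\begin{equation}\label{eq fourth}
H\,\E[G^2G'^2]\le\sum_zg(z)^2g'(z)^2+4LK/H.
\end{equation}

The $\chi_z$ for affinely independent $z$ are independent, with mean
zero. So $\E[\chi_{z_1}\chi_{z_2}\chi_{z_3}\chi_{z_4}]$ vanishes
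unless $z_1+z_2+z_3+z_4=0$. In that case it equals $H^{-3}-H^{-4}$
plus a correction. The correction is zero if the $z_i$ are distinct,
lies in $[0,H^{-2}]$ if they form two different pairs, and is at most
$1/H$ if they are all equal. The corrections therefore contribute at
most $3L^2/H^2+\sum_zg(z)^2g'(z)^2/H$ to $\E[G^2G'^2]$.

For the main term, let $\theta\in\mF_2^\ell$ and put
\[
\tilde g(\theta):=\sum_zg(z)(-1)^{\theta\cdot z}
=\sum_{0\ne b\in\mF_2^j}
\E\big[f(\lambda,\zeta)(-1)^{b\cdot\zeta}\mid\lambda^Tb=\theta\big].
\]
Then $|\tilde g|\le K$, and so
\[
\sum_{z_1+z_2+z_3+z_4=0}g(z_1)g(z_2)g'(z_3)g'(z_4)
=\E_\theta[\tilde g^2\tilde g'^2]\le K^2\sum_zg'(z)^2\le K^2L.
\]
Since $L\le K\le H$, this proves (\ref{eq fourth}).
\end{proof}

The next lemma carries the soundness of Lemma~\ref{lem pcp} over to
lists. It is essential that the bound is linear in $L$ rather than
quadratic.

\begin{lemma}\label{lem repeat}
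Suppose $\phi$ is unsatisfiable, $R\ge4$, $1\le r\le R$, and
$L\le t^5$ is a positive integer. For each $\bv\in V^{t+r}$, let
$p_\bv,p'_\bv:\Sigma^{t+r}\to[0,1]$ each have sum at most $L$. Let
$\bv,\bv'$ and $\pi,\pi'$ be the tuples and permutations that the
verifier chooses for the two provers of stage $r$. Then
\[
\E\sum_{z,\alpha,\beta}p_\bv(\pi(z,\alpha))\,p'_{\bv'}(\pi'(z,\beta))
=O(2^{-10r}L),
\]
where the sum is over $z\in\Sigma^t$ and valid
$(\alpha,\beta)\in\Sigma^r\times\Sigma^r$.
\end{lemma}

\begin{proof}
Each function is a convex combination of indicators of sets of size at
most $L$. By bilinearity we may assume that they are all such
indicators. The sum then counts certain triples $(z,\alpha,\beta)$, at
most $L^2$ of them. The {\em left fiber} of $z$ is the set of $\alpha$
with $p_\bv(\pi(z,\alpha))=1$, and the right fiber is defined
similarly.

The entries of $\bv$ are independent and identically distributed, so
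$\pi$ is independent of $\bv$. Two given words at Hamming distance at
least $50$ agree on all the positions holding $\bc$ with probability
at most $(r/t)^{50}\le t^{-25}$. So except with probability
$2L^2t^{-25}$, every fiber has diameter less than $50$, and hence size
at most $s:=(1+2^ar)^{50}$. The exceptional event contributes at most
$2L^4t^{-25}\le2\cdot2^{-10r}L$ to the expectation.

Now play the game of Lemma~\ref{lem pcp} by min-wise sampling
\cite{Bro}. The players share $\bc,\pi,\pi'$ and a random ordering of
$\Sigma^t$. Each takes the first $z$ whose fiber on its own side is
nonempty, and outputs a random member of that fiber. At most $2L$
values of $z$ have a nonempty fiber on either side. So outside the
exceptional event, each counted triple is the one selected with
probability at least $1/(2Ls^2)$, and then the players win. Randomness
cannot raise their success probability above $2^{-11r}$. The remaining
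contribution is therefore at most $2Ls^22^{-11r}=O(2^{-10r}L)$.
\end{proof}

Let $0<\eta<1$. Given a set of answers divided into slots, a
{\em request} is a function $w$ from the answers to $[0,1]$ that is
nonzero on at most one answer in each slot. For a nonempty family
$\cF$ of sets of answers, and a set $\Lambda$ of answers, called a
{\em list}, define the {\em deficiency}
\[
\df(\cF,\Lambda):=\max_w\min_{U\in\cF}
\Big(\sum_{\zeta\notin\Lambda\cup U}w(\zeta)
-\eta\sum_\zeta w(\zeta)\Big)\ \ge\ 0.
\]
It is small if every request, apart from its listed answers, can be
nearly met by a member of $\cF$. Put
\[
D:=2^{4a+13},\qquad L_r:=\eta4^rk,\qquad\Delta_r:=\eta k/(8D)^r.
\]
A family $\cF$ for a stage $r$ prover is {\em rich} if
$\df(\cF,\Lambda)\le\Delta_r$ for some list with $|\Lambda|\le L_r$.

\begin{theorem}\label{thm refute}
There is a constant $\eta>0$ such that the following holds for all
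large $t$. Suppose $\phi$ is unsatisfiable, and a family $\cF_P(q)$ is
given for each prover $P$ and question $q$. Let $q_P$ be the questions
chosen by the verifier. With probability at least $3/4$, either some
$\cF_P(q_P)$ is not rich, or there is a refutation with
$U_P\in\cF_P(q_P)$ for all $P$.
\end{theorem}

\begin{proof}
Take $\eta$ to be a small power of $1/2$. The constants in $O()$ below
do not depend on it. Give each prover of stage $r$, for each question,
a list of exactly $L_r$ answers, witnessing richness if the family is
rich.

An {\em atom} of stage $r$ is a triple $(\xi,\alpha,\beta)$, with
$\xi\in\mF_2^{\log H_r}$ and $(\alpha,\beta)$ a valid pair of length
$r$. Its left answer is $A\xi+A'\alpha$, and its right answer is
defined similarly. At stage $0$ its only answer is $\xi$. At most
$2^{2ar}H_r/K_r\le D^r$ atoms have the same left answer, or the same
right answer. Truncation gives each atom a parent in the previous
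stage, and an atom has at most $D$ children.

We choose the sets $U_P$ stage by stage, stopping if we meet a family
that is not rich. The {\em pending} atoms are all the atoms of stage
$0$, and afterwards the children of the previous survivors. A pending
atom {\em survives} if none of its answers is in the corresponding
$U_P$. We aim to have at most
\[
s_r:=\sqrt\eta\,k/8^r
\]
survivors at stage $r$. Since $s_R<1$, and a candidate avoiding every
$U_P$ gives a survivor at every stage, this yields a refutation. At
stage $0$ each slot has one answer, and the request $w\equiv1$ gives a
set that leaves at most $L_0+\eta k+\Delta_0=3\eta k\le s_0$
survivors.

Suppose we reach stage $r\ge1$ with at most $s_{r-1}$ survivors, and
so with at most $8Ds_r$ pending atoms. These are independent of the
choices $\pi,A,A'$ for the two provers of stage $r$. A pending atom is
{\em crowded} on the left if its left answer shares a slot with a
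different left answer of a pending atom. Two atoms with different
$(\xi,\alpha)$ land in the same slot with probability at most $1/B_r$.
The same holds on the right, so the expected number of crowded atoms
is at most
\[
2(8Ds_r)^2/B_r=O(\sqrt\eta\,4^{-r}s_r).
\]

On each side, let $w(\zeta)$ be $D^{-r}$ times the number of pending
atoms that have answer $\zeta$ and are not crowded on that side. This
is a request, and we choose $U_P$ to meet it as well as possible. The
number of uncrowded pending atoms whose answer is neither listed nor
in $U_P$ is then at most
\[
8\eta Ds_r+D^r\Delta_r=O(\sqrt\eta\,s_r)\le s_r/4.
\]
Hence all but $s_r/2$ survivors are either crowded on some side or
listed on both sides.

To count the latter, fix $\bc$, the edges, and the two permutations.
For $\alpha\in\Sigma^r$, let $f_\alpha(\lambda_0,\zeta)$ be the
probability over $A'$ that $\zeta+A'\alpha$ is listed, when the left
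question is formed with $\lambda_0$ in place of $Ah_r$. This function
satisfies the hypothesis of Lemma~\ref{lem mix}, with $L=L_r$. The
associated $F_\alpha(h_r,\xi)$ is the probability over $A,A'$ that the
atom $(\xi,\alpha,\beta)$ is listed on the left. The associated
$g_\alpha(z)$ equals $g_\bv(\pi(z,\alpha))$, where
\[
g_\bv(\omega):=\Pr_\lambda[\lambda\omega
\text{ is in the list for }(\bv,\lambda)]-L_r/K_r.
\]
This function depends only on $\bv$, and
$\sum_\omega g_\bv(\omega)^2\le L_r$ by the first claim of
Lemma~\ref{lem mix}. Define $F'_\beta$ and $g'_{\bv'}$ similarly on
the right.

Given $h$, an atom is listed on both sides with probability
$F_\alpha F'_\beta$. This is at most $\gamma:=\eta^{1/10}2^{-r}$
unless both factors exceed $\gamma$. Note that $4L_r/K_r\le\gamma$.
Apply Lemma~\ref{lem mix} to each of the at most $2^{2ar}$ valid pairs
$(\alpha,\beta)$, and then apply Lemma~\ref{lem repeat} to the squares
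of $g_\bv$ and $g'_{\bv'}$. The expected number of pending atoms
listed on both sides is at most
\[
8D\gamma s_r+O(\gamma^{-4})\big(2^{-10r}L_r+2^{2ar}L_rK_r/H_r\big)
=O(\eta^{1/10}2^{-r}s_r).
\]
By Markov's inequality, stage $r$ is the first to leave too many
survivors with probability $O(\eta^{1/10}2^{-r})$. For small $\eta$,
these probabilities sum to at most $1/4$.
\end{proof}

\subsection{Short lists from small covers}\label{sec gadget}

Suppose we have $B$ slots of $\mu$ answers each, and let $d\ge8\mu$ be
even. We define a random collection of labeled blocks in the grid
$[d]^B\times[d]^B$, called a {\em gadget}. It is a randomized variant
of the construction of Pach and Tardos \cite{PT}.

A {\em switch} of level $i\in[B]$ is the set of points with given
values of
\[
x_1,\dots,x_{i-1},\quad\lceil x_i/2\rceil,\quad y_i,\dots,y_B.
\]
The parity of $x_i$ splits a switch into two halves, each a block.
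Each switch picks a random half, and a random {\em label} from slot
$i$. The gadget consists of the picked halves, with their labels.
There are $d^{B+1}/2$ switches of each level, so the expected number
of blocks with a given label is $\rho:=d^{B+1}/(2\mu)$. Let $U(p)$ be
the set of labels of the blocks containing the point $p$.

\begin{lemma}\label{lem gadget}
Let $0<\eta<1$. For each point $p$, fix a family $\cF_p$ of sets of
answers, with $\emptyset\in\cF_p$. Let $\kappa$ be the least number of
blocks of the gadget that cover all $p$ with $U(p)\notin\cF_p$. Then
there are lists $\Lambda_p$ with
\[
\avg_p|\Lambda_p|\le\frac{4\,\E\kappa}{\eta^2\rho},\qquad
\avg_p\df(\cF_p,\Lambda_p)\le\frac{8\eta B\mu^2}d.
\]
\end{lemma}

\begin{proof}
For each outcome of the gadget fix a smallest cover $Z$, regarded as a
set of switches. A switch $\sigma$ {\em lists} $\zeta$ if
\[
\Pr[\sigma\in Z\text{ and }\sigma\text{ has label }\zeta]
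\ge\eta^2/(4\mu).
\]
Let $\Lambda_p$ consist of the answers listed by switches containing
$p$. A switch lists at most $4\mu\Pr[\sigma\in Z]/\eta^2$ answers, and
contains a $1/(\mu\rho)$ fraction of the points. The first bound
follows.

Next we construct a random {\em route}, comprising one half of each
switch, that avoids the cover. Fix the labels. The choices of halves
are the vertices of a Boolean cube. Put a token on each vertex, and
let the token carry the set $Z$ of that vertex. For each switch
$\sigma$ in turn, consider every cube edge in direction $\sigma$, and
exchange its two tokens if either carries a set containing $\sigma$.
The route for an outcome is the final position of its token. Say that
$\sigma$ is {\em flipped} if the route does not use its picked half.

The tokens are permuted, so the route is uniform and independent of
the labels. Every switch in $Z$ is flipped. For fixed labels, $\sigma$
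is flipped with at most twice the probability that $\sigma\in Z$. So
if $\sigma$ does not list $\zeta$, then
\begin{equation}\label{eq flip}
\Pr[\sigma\text{ is flipped and has label }\zeta]\le\eta^2/(2\mu).
\end{equation}

For each $p$, take a request $w_p$ attaining $\df(\cF_p,\Lambda_p)$,
and take one answer $\zeta_i(p)$ from each slot $i$, so that these
answers include the support of $w_p$. Let $E_p$ be the event that, for
every $i$, the level $i$ switch containing $p$ has label $\zeta_i(p)$
and its route half contains $p$. Then $\Pr[E_p]=(2\mu)^{-B}$. When
$E_p$ occurs, the blocks containing $p$ are those of its unflipped
switches. So $p$ is not covered by $Z$, and $U(p)\in\cF_p$. It follows
that
\begin{equation}\label{eq def}
\df(\cF_p,\Lambda_p)\le\sum_{i:\ \zeta_i(p)\notin\Lambda_p}
w_p(\zeta_i(p))\Pr[\text{its level $i$ switch is flipped}\mid E_p]
-\eta\sum_\zeta w_p(\zeta).
\end{equation}

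Fix a switch $\sigma$ of level $i$, and an answer $\zeta$ of slot $i$
that it does not list. Put
\[
w^*:=\sum_{p\in\sigma}w_p(\zeta),\qquad
G:=(2\mu)^B\sum_{p\in\sigma}w_p(\zeta)\one[E_p].
\]
If $p$ and $p'$ have $o(p,p')$ switches in common, then
$\Pr[E_p\cap E_{p'}]\le(2\mu)^{o(p,p')-2B}$. The levels of the common
switches form an interval. For fixed $p\in\sigma$ and random
$p'\in\sigma$, this interval reaches level $i+j$ with probability at
most $d^{-j}$, and likewise level $i-j$. The two ends are independent,
since one depends on $x$ and the other on $y$. Hence
\[
\avg_{p'\in\sigma}(2\mu)^{o(p,p')-1}\le(1-2\mu/d)^{-2}\le1+8\mu/d.
\]
Since the weights are at most $1$, we have
$\sum_{p'\in\sigma}w_{p'}(\zeta)(2\mu)^{o(p,p')-1}\le
w^*+8\mu|\sigma|/d$, and so
\[
\E G^2\le2\mu\,(w^*+8\mu|\sigma|/d)^2.
\]

Now sum (\ref{eq def}) over $p$. The contribution of $(\sigma,\zeta)$
to the first term is the expectation of $G$ times the indicator of the
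event in (\ref{eq flip}). By Cauchy--Schwarz this is at most
$\eta(w^*+8\mu|\sigma|/d)$. The terms $\eta w^*$ are canceled by the
last term of (\ref{eq def}). What remains is at most $8\eta B\mu^2/d$
per point.
\end{proof}

\subsection{Few containers for all covers}

A cover of the final instance may depend on all of our random choices,
while Lemma~\ref{lem gadget} needs families that are fixed in advance.
We bridge this gap with hypergraph containers, which Balogh and
Solymosi \cite{BS} have used to prove lower bounds for nets.

Let $X=X_1\times\dots\times X_T$ and $Y=Y_1\times\dots\times Y_T$,
where $|X_i|=|Y_i|=W_i\ge2$, and let $W:=\prod_iW_i$. The
{\em $i$th port} of a point $(x,y)$ is
$(i;x_1,\dots,x_i;y_i,\dots,y_T)$. (The same pattern of overlaps
appears in multilayered PCPs \cite{DGKR}.) For each $i$ there is a set
of {\em colors}, and $\cR$ is a set of sequences having one color for
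each $i$. Let $\cV$ be the set of pairs consisting of a port and a
color with the same index. A point is {\em safe} for $C\subseteq\cV$
if no sequence in $\cR$, paired with the ports of the point, lies
entirely in $C$.

\begin{lemma}\label{lem containers}
Let $\Gamma$ be sufficiently large. Suppose $T\le\Gamma$, each index
has at most $\Gamma$ colors, and each $W_i\le\Gamma^{21}$. Then there
is a collection of at most $\exp(W\Gamma^7)$ subsets of $\cV$, called
{\em containers}, with two properties. Any set for which all points
are safe lies in a container. For each container, at least half the
points are safe.
\end{lemma}

\begin{proof}
The construction is that of Campos and Samotij \cite[Theorem B]{CS};
we include the argument because we need unequal probabilities. Let
$\cI$ be the family of sets for which all points are safe. It is
closed under taking subsets. Let the random set $Q$ contain each pair
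$v$ of index $i$ independently with probability $p_v:=1/W_i$. There
are $WW_i$ ports of index $i$, so
\[
s:=-\sum_v\ln(1-p_v)\le2W\Gamma^2.
\]
Put $\varphi(F):=\Pr[F\cup Q\in\cI]$ and $\theta:=1/(10\Gamma^4)$. If
$F\in\cI$, then $\varphi(F)\ge\Pr[Q=\emptyset]=e^{-s}$.

Given $I\in\cI$, start with $F=\emptyset$. While some $v\in I$ has
$\varphi(F\cup\{v\})<(1-\theta)\varphi(F)$, add it to $F$. This stops
with $|F|\le s/\theta\le20W\Gamma^6$, and then $I$ lies in the
container
\[
C:=\{v\mid\varphi(F\cup\{v\})\ge(1-\theta)\varphi(F)\}.
\]
Since $|\cV|\le W\Gamma^{23}$, the number of possible sets $F$ is at
most
\[
(\Gamma^{23})^{20W\Gamma^6}(1+\Gamma^{-23})^{|\cV|}\le\exp(W\Gamma^7).
\]

Let $Q'$ be $Q$ conditioned on $F\cup Q\in\cI$, and reveal $Q'\cap C$
one element at a time. The conditional probability $p'_v$ that
$v\in Q'$ is at most $p_v$, because $\cI$ is closed under subsets.
Also $\E p'_v=p_v\varphi(F\cup\{v\})/\varphi(F)\ge(1-\theta)p_v$. By
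convexity, the relative entropy of a $p'_v$-coin with respect to a
$p_v$-coin is at most $-(1-p'_v/p_v)\ln(1-p_v)$. By the chain rule,
the relative entropy of $Q'\cap C$ with respect to $Q\cap C$ is at
most $\theta s$. As $Q'\cap C$ always lies in $\cI$,
\begin{equation}\label{eq indep}
\Pr[Q\cap C\in\cI]\ge e^{-\theta s}\ge\exp(-W/(5\Gamma^2)).
\end{equation}

Suppose more than half of the $W^2$ points are unsafe for $C$. For
each of them choose a witness, a set of $T$ pairs in $C$. A witness
lies in $Q$ with probability $1/W$, so the expected number $M$ of
witnesses in $Q$ is at least $W/2$. Let $M'$ be the sum, over ordered
pairs of intersecting witnesses, equal or not, of the probability that
both lie in $Q$. Janson's inequality \cite[Theorem 2.14]{JLR} states
that $Q$ contains no witness with probability at most
$\exp(-M^2/(2M'))$.

Fix a point and indices $i\le j$. At most $\prod_{l\notin[i,j]}W_l$
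points have $i$ and $j$ as the first and last indices at which they
share a port with it. The pairs of their witnesses with indices
outside $[i,j]$ lie in $Q$ with probability
$\prod_{l\notin[i,j]}W_l^{-1}$. So $M'\le T^2M$, and
$\Pr[Q\cap C\in\cI]\le\exp(-W/(4\Gamma^2))$. This contradicts
(\ref{eq indep}).
\end{proof}

\subsection{Hardness of covering by blocks}

\begin{theorem}\label{thm blocks}
There are constants $\delta>0$ and $t_0$, and a randomized algorithm
with the following behavior. Given a 3SAT formula $\phi$ of size $N$
and a power of two $t\ge t_0$, it outputs a set $\mM$ of points in a
string grid, a collection $S$ of blocks covering $\mM$, and a number
$c^*$. The running time and the side of the grid are at most
$2^{O(t^3)}N^{O(t^2)}$. With probability at least $9/10$, the smallest
cover has size at most $30c^*$ if $\phi$ is satisfiable, and more than
$\delta t^3c^*$ if it is not.
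\end{theorem}

\begin{proof}
Take $\eta$ from Theorem~\ref{thm refute}, and let
$\delta:=\eta^3/1000$.

\paragraph{The instance.}
Divide the slots of each stage $r$ prover into as few {\em chunks} as
possible, each of at most $t^2/(r+1)$ slots. Number all the chunks
$1,\dots,T$. Then
\[
T=O\Big(\sum_{r\le R}\big(1+(r+1)t/2^r\big)\Big)=O(t).
\]
If chunk $i$ has stage $r$ and $\ell_i$ slots, it uses the gadget of
Section~\ref{sec gadget} with $B=\ell_i$, $\mu=\mu_r$ and
$d=d_r:=800(2^{11}D)^r$. The side of this gadget is
$n_i:=d_r^{\ell_i}=2^{O(t^2)}$. A {\em color} of chunk $i$ is a pair
$(q,U)$, where $q$ is a question for its prover, and $U$ is a set of
answers of the chunk with at most one in each slot.

Choose a large multiple $\Gamma=2^{O(t^2)}N^{O(t)}$ of $td_R$ that
exceeds $T$, the number of colors of each chunk, and the numbers of
points and blocks of each gadget. Put
\[
b_i:=2^{1-r}\mu_r\Gamma^{20}/d_r,\qquad
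X_i:=[b_i]\times[d_r]^{\ell_i},\qquad
Y_i:=[d_r]^{\ell_i}\times[b_i].
\]
Here $b_i$ is an integer between $\Gamma^{19}$ and $\Gamma^{20}$. The
grid $\prod_iX_i\times\prod_iY_i$ has side
$W\le\Gamma^{21T}=2^{O(t^3)}N^{O(t^2)}$. Let $c^*:=W\Gamma^{20}$.

Make an independent {\em copy} of gadget $i$ for each choice of
$x_1,\dots,x_{i-1}$, of $y_{i+1},\dots,y_T$, and of the two $[b_i]$
digits of $x_i$ and $y_i$. A port of index $i$ is then just a point of
such a copy. A block of the copy determines a block of the whole grid,
namely the points whose $i$th port it contains. These blocks form $S$.
There are $Wb_i/n_i\ge W\Gamma^{18}$ copies of gadget $i$, and the
expected number of their blocks with a given label is
\begin{equation}\label{eq weight}
\frac{Wb_i}{n_i}\cdot\frac{n_id_r}{2\mu_r}=2^{-r}c^*.
\end{equation}

Independently, give each copy a question $q$, distributed as the
verifier's question to its prover. The port $p$ of that copy receives
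the color $(q,U(p))$. Let $\cR$ consist of the color sequences for
which some possible outcome of the verifier has both of the following
properties: the question of every chunk is the one put to its prover,
and the unions of the sets $U$ over the chunks of each prover form a
refutation. Let $\mM$ be the set of points whose ports have a color
sequence in $\cR$. Candidates always exist, so $S$ covers $\mM$. We
can compute $\mM$ within the stated time by enumerating points,
outcomes and candidates. (We ignore the negligible error caused by
sampling with fair coins.)

\paragraph{Satisfiable formulas.}
Let $\psi$ be as in Lemma~\ref{lem pcp}. From a copy with question
$(\bv,\lambda)$, take all the blocks with label $\lambda\psi(\bv)$.
For a point of $\mM$, consider an outcome of the verifier that
certifies its membership. Applying $\psi$ to $\bc$ and to the
endpoints of the edges gives a candidate. One of its answers is in the
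refutation, and the block with that label covers the point. By
(\ref{eq weight}), the expected size of this cover is at most
$(1+2\sum_{r\ge1}2^{-r})c^*=3c^*$. Now apply Markov's inequality.

\paragraph{Unsatisfiable formulas.}
Apply Lemma~\ref{lem containers}, noting that the containers do not
depend on the random choices. For a container $C$, a port $p$ and a
question $q$, put
\[
\cF(p,q):=\{\emptyset\}\cup\{U\mid(p,(q,U))\in C\}.
\]
For a copy with question $q$, consider the least number of its blocks
that cover its ports $p$ with $U(p)\notin\cF(p,q)$. Let $\kappa(C)$ be
the sum of these numbers over all copies. Let $\iota(C)$ be the number
of copies having a port $p$ with $U(p)=\emptyset$ and
$(p,(q,\emptyset))\notin C$.

Each of $\kappa(C)$ and $\iota(C)$ is a sum $\Theta$ of independent
variables with values in $[0,\Gamma]$. Since $e^{-u}\le1-u/2$ on
$[0,1]$, we have $\E e^{-\Theta/\Gamma}\le e^{-\E\Theta/(2\Gamma)}$.
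So $\Theta<\E\Theta/2-2W\Gamma^8$ has probability at most
$\exp(-2W\Gamma^7)$. By the union bound, with probability at least
$9/10$ every container satisfies
\begin{equation}\label{eq conc}
\E\kappa(C)\le2\kappa(C)+4W\Gamma^8,\qquad
\E\iota(C)\le2\iota(C)+4W\Gamma^8.
\end{equation}

Suppose that (\ref{eq conc}) holds, and that there is a cover of size
at most $\delta kc^*$. Let $I$ consist of the ports that lie in no
block of the cover from their own copy, each paired with its color.
All points are safe for $I$, since an unsafe point would be an
uncovered point of $\mM$. Fix a container $C\supseteq I$. Then
$\kappa(C)\le\delta kc^*$ and $\iota(C)=0$, so
\[
\E\kappa(C)\le3\delta kc^*,\qquad\E\iota(C)\le4W\Gamma^8.
\]
These expectations are over a fresh run of the construction, with $C$
fixed.

Apply Lemma~\ref{lem gadget} to the families $\cF(p,q)$, for each copy
and each $q$, obtaining lists $\Lambda(p,q)$. For a grid point with
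ports $p_1,\dots,p_T$, let $\cF_P(q)$ consist of all unions of one
member of $\cF(p_i,q)$ for each chunk $i$ of $P$. Let $\Lambda_P(q)$
be the union of the corresponding lists. The deficiency of this pair
is at most the sum of the deficiencies for the chunks.

Choose a random grid point, and independently run the verifier.
Consider five bad events.
\begin{enumerate}
\item The point is unsafe for $C$. This has probability at most $1/2$.

\item For some chunk $i$, of a prover $P$, we have
$(p_i,(q_P,\emptyset))\notin C$. A given port has $U(p)=\emptyset$
with probability $2^{-\ell_i}\ge1/\Gamma$, independently of the
question of its copy. So this event has probability at most
$T\Gamma\,\E\iota(C)/(W\Gamma^{18})\le0.01$.

\item Some list $\Lambda_P(q_P)$ is longer than $L_r$, where $r$ is
the stage of $P$. By Lemma~\ref{lem gadget} and (\ref{eq weight}), its
expected length is at most
\[
\frac{4\,\E\kappa(C)}{\eta^22^{-r}c^*}
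\le\frac{12\delta}{\eta^3}\,2^{-r}L_r.
\]
Summing over the provers, the probability is at most $0.036$.

\item Some $\df(\cF_P(q_P),\Lambda_P(q_P))$ exceeds $\Delta_r$. Its
expectation is at most $8\eta B_r\mu_r^2/d_r=2^{-r}\Delta_r/100$, so
the probability is at most $0.03$.

\item All the families $\cF_P(q_P)$ are rich, but they contain no
refutation. For each grid point this has probability at most $1/4$, by
Theorem~\ref{thm refute}.
\end{enumerate}
These probabilities sum to less than $1$, so some outcome avoids all
five events. Avoiding the last three gives a refutation. Avoiding the
second ensures that its colors, paired with the ports of the point,
all lie in $C$. So the point is unsafe, a contradiction.
\end{proof}

\section{Applications}

\subsection{Covering with Unit Balls}

We place the points on a cylinder of radius $1$, and the centers of
the balls very near its axis. Such a ball meets the cylinder in a thin
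sliver. The angular extent of the sliver will select a suffix of $y$,
and its position and width along the axis will select a prefix of $x$.
(Widely spaced digit expansions are used to isolate prefixes in
\cite{CXZ} as well.)

\begin{lemma}\label{lem embed}
For a string grid of side $W\ge3$, there are maps from its points to
rational points of $\mR^3$, and from its blocks to unit balls with
rational centers, such that a point lies in a block if and only if its
image lies in the corresponding ball. The maps are computable in time
polynomial in $W$.
\end{lemma}

\begin{proof}
Number $Y$ as $1,\dots,W$, with the last digit most significant, so
that the strings with a given suffix form an interval. Regard the
digits of $x$ as integers in $[0,W-1]$, and let $\tau:=W^{-10}$. Map
$(x,y)$ to $(\xi(x),u(y))$, where
\[
\xi(x):=\sum_jx_j\tau^{2j},\qquad
u(y):=\frac{(1-y^2,\ 2y)}{1+y^2}.
\]
Note that $u(y)$ is a unit vector.

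Consider a block with prefix $x^0_1,\dots,x^0_i$ and interval
$\{y_0,\dots,y_1\}$. Put $\alpha:=y_0-\frac12$, $\beta:=y_1+\frac12$,
and
\[
\xi_0:=\sum_{j\le i}x^0_j\tau^{2j},\qquad s:=\tau^{2i+1},\qquad
v:=\frac{(1-\alpha\beta,\ \alpha+\beta)}{1+\alpha\beta}.
\]
Then $|v|\le3$, and
\[
v\cdot u(y)-1=\frac{2(y-\alpha)(\beta-y)}{(1+\alpha\beta)(1+y^2)}.
\]
This is positive exactly when $y$ is in the interval, and its absolute
value is always at least $1/(8W^4)$.

Center the ball at $(\xi_0+s,\ s^2v/2)$. The image of $(x,y)$ lies in
it if and only if
\begin{equation}\label{eq ball}
\Big(\frac{\xi(x)-\xi_0}s-1\Big)^2+\frac{s^2|v|^2}4\le v\cdot u(y).
\end{equation}
If $x$ does not have the given prefix, then
$|\xi(x)-\xi_0|\ge\tau^{2i}/2=s/(2\tau)$. The left side of
(\ref{eq ball}) then exceeds $3$, and the inequality fails. If $x$ has
the prefix, then $0\le\xi(x)-\xi_0\le2W\tau s$, and the left side
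differs from $1$ by at most $4W\tau<1/(8W^4)$. In that case
(\ref{eq ball}) holds exactly when $y$ is in the interval.

A string has at most $\log W$ digits, so all coordinates have
$O(\log^2W)$ bits.
\end{proof}

\begin{theorem}\label{thm balls}
There is a constant $c_0>0$ with the following property. Suppose that
a polynomial time algorithm, possibly randomized, is given $m$ points
in $\mR^3$ and $n$ unit balls that cover them, and finds a cover
within a factor $c_0\log(m+n)$ of optimal whenever $m+n$ is large.
Then 3SAT has a bounded-error randomized algorithm with running time
$2^{O(\log^3N)}$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm blocks}, with $t$ the least power of two that
is at least $\max(t_0,\log N)$, and then apply Lemma~\ref{lem embed}.
This takes time $2^{O(t^3)}$, and $\log(m+n)\le c_1t^3$ for a constant
$c_1$. If $c_0\le\delta/(30c_1)$, then comparing the size of the cover
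found with $\delta t^3c^*$ decides satisfiability, with bounded error.
\end{proof}

Exchanging points and centers gives the same result for hitting unit
balls with points from a given set. Taking $t$ to be a large constant
shows that neither problem has a constant-factor approximation unless
$\mathrm{NP}=\mathrm{RP}$.

\subsection{Nets for Balls}

\begin{theorem}\label{thm nets}
For every $r\ge64$ there is a set of unit balls in $\mR^3$ for which
every $1/r$-net has size $\Omega(r\log r)$. There is also a set $P$ of
points in $\mR^3$ such that $\Omega(r\log r)$ points of $P$ are needed
to meet every unit ball that contains at least $|P|/r$ of them.
\end{theorem}

\begin{proof}
Use a single gadget, with $\mu=1$, $d=8$ and
$B=\lfloor\log_8r\rfloor-1$. It has $n=B\rho$ blocks, where
$r/16<\rho\le r/2$. A point in at least $B/2$ blocks is thus in at
least $n/r$ blocks.

Apply Lemma~\ref{lem gadget} with $\eta=1/8$, letting each $\cF_p$
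consist of the sets of fewer than $B/2$ answers. The request
$w\equiv1$ shows that $\df(\cF_p,\Lambda_p)\ge B/2-|\Lambda_p|-B/8$.
The average deficiency is at most $B/8$, so
\[
B/4\le\avg_p|\Lambda_p|\le256\,\E\kappa/\rho.
\]
For some outcome, therefore, $n/1024=\Omega(r\log r)$ blocks are
needed to cover the points that lie in at least $B/2$ blocks.
Lemma~\ref{lem embed} now gives the first claim. For the second, let
$P$ be the set of centers.
\end{proof}

Both bounds match the general upper bound of Haussler and Welzl
\cite{HW}.

\subsection{Covering with Rectangles, Halfspaces and Cubes}

\begin{theorem}\label{thm others}
Theorem~\ref{thm balls} also holds for covering by axis-parallel
rectangles in $\mR^2$, by halfspaces in $\mR^4$, and by axis-parallel
unit cubes in $\mR^4$.
\end{theorem}

\begin{proof}
It is enough to realize blocks by these objects. Number $X$ as
$1,\dots,W$ with the first digit most significant, and number $Y$ as
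before. Each block is then the set of grid points in a rectangle
$[x_0,x_1]\times[y_0,y_1]$. For cubes, map $(x,y)$ to $(x,-x,y,-y)/W$,
and map the rectangle to the unit cube whose largest corner is
$(x_1,-x_0,y_1,-y_0)/W$. For halfspaces, apply Lemma~\ref{lem embed}
and then the lifting $p\mapsto(p,|p|^2)$.
\end{proof}

\section{Conclusion}

In three dimensions, covering by unit cubes has a constant-factor
approximation \cite{CV}, while covering by unit balls is as hard to
approximate as general set cover, up to a constant factor. For cubes,
the logarithmic lower bound appears one dimension higher.

Our reduction is randomized, and for a logarithmic gap it takes
quasi-polynomial time. We do not know whether the same lower bound
follows from $\mathrm{P}\ne\mathrm{NP}$ alone. We have also made no
attempt to find the best constant $c_0$.

\end{document}
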